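# Non-uniqueness for the $v_{n/2}$-Yamabe problem in every even dimension $n\ge 6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gursky and Streets proved that the functional of the $v_{n/2}$-Yamabe problem is geodesically convex on the set of metrics satisfying an Andrews-type inequality. They conjectured that, away from the round sphere, solutions are unique whenever this set is nonempty. We disprove the conjecture in every even dimension $n\ge6$. A conformal class on a simply connected manifold can contain arbitrarily many non-isometric, almost Einstein solutions that satisfy the inequality, and as many that violate it.

## 1. Introduction

Let $(M^n,g)$ be closed, let $n=2m$, and write $g_u=e^{-2u}g$. Let $A$ be the Schouten tensor. Let $v_m$ be the renormalized volume coefficient, normalized to equal $\sigma_m(A)$ for locally conformally flat metrics. Graham [G, Theorem 1.5] showed that, for a natural symmetric tensor $L$,
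$$\frac{d}{dt}v_m(g_u)=n\dot u\,v_m+\nabla_i(L^{ij}\nabla_j\dot u).\tag{1.1}$$
If $\operatorname{Ric}=(n-1)g$, then
$$v_m=\nu:=2^{-m}\binom nm,\qquad L=\nu g^{-1}.$$

Let $\mathcal C_m^+$ be the set of conformal metrics with $v_m>0$ and $L>0$. Gursky and Streets [GS1] give it the formal metric $\int\phi\psi\,v_m\,dV$. They construct a functional $F$ with $dF(\phi)=\int\phi(\bar v-v_m)\,dV$, where bars denote averages. Its Hessian is
$$\bar v\Big(\int \frac{L(d\phi,d\phi)}{v_m}\,dV-n\int(\phi-\bar\phi)^2\,dV\Big).\tag{1.2}$$
Outside the class of the round sphere, their inequality (A) says that (1.2) is positive for nonconstant $\phi$. Their main theorem is that $F$ is geodesically convex on the set $\mathcal C^+_{(A)}\subset\mathcal C_m^+$ where (A) holds.

**Conjecture** [GS1, Conjecture 1.3]. *If $\mathcal C^+_{(A)}\neq\emptyset$ and $(M,g)$ is not conformal to the round sphere, then $[g]$ contains a metric of constant $v_m$, unique up to scale.*

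### Previous results

- For $n=4$, (A) holds on all of $\mathcal C_2^+$ and solutions are unique [GS2]. See also He [H].
- For locally conformally flat metrics with $A\in\Gamma_m^+$, (A) holds [GS1] and the solutions have constant curvature [Vi], [HXZ].
- Non-round positive Einstein metrics are nondegenerate local extrema [CFG], [GMS], and they persist as solutions in nearby classes [GMS].
- The covering method of Andrade, Case, Piccione and Wei gives non-uniqueness for $v_k$-type problems. As surveyed in [C], it needs $2k<n$ and an infinite fundamental group.

To my knowledge, the conjecture was open in every even dimension $n\ge6$. It was also not known whether (A) follows from $A\in\Gamma_m^+$ on $\mathcal C_m^+$.

### New results

**Theorem 1.** *Let $n=2m\ge6$. Put $M=S^6$ if $n=6$, and $M=S^{n-5}\times S^3\times S^2$ if $n\ge8$. For every $J\ge1$ and $\eta>0$ there is a conformal class on $M$, not locally conformally flat, containing $2J$ pairwise non-isometric smooth metrics $\hat g$ such that:*

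1. *$v_m(\hat g)=\nu$;*
2. *$|\operatorname{Ric}(\hat g)-(n-1)\hat g|+|L(\hat g)-\nu\hat g^{-1}|<\eta$ everywhere;*
3. *$J$ of them lie in $\mathcal C^+_{(A)}$, while at each of the other $J$ the form (1.2) takes a negative value.*

*For $J=1$ the same holds on $S^8$, $S^{10}$ and $S^{12}$.*

For small $\eta$, all these metrics have $A>0$. So the conjecture cannot be repaired by imposing any of the cone conditions $A\in\Gamma_k^+$.

**Corollary 2.** *Each of the following statements holds for all closed conformal manifolds of even dimension $n$ if and only if $n\le4$.*

(a) *Except on the round sphere, $\mathcal C^+_{(A)}$ contains at most one metric of constant $v_m$, up to scale.*

(b) *The Hessian of $F$ is nonnegative on $\mathcal C_m^+\cap\{A\in\Gamma_m^+\}$.*

*Moreover, for even $n\ge6$, two points of $\mathcal C^+_{(A)}$ need not be joined by a geodesic in $\mathcal C^+_{(A)}$.*

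*Proof.* The case $n=2$ follows from uniformization and Andrews' inequality, and the case $n=4$ is [GS2]. Theorem 1 refutes (a) and (b) for $n\geq 6$.

Suppose a geodesic in $\mathcal C^+_{(A)}$ joins two of our solutions. Then $F$ is convex along it and critical at both ends, so (1.2) vanishes on $\dot u$. Hence $\dot u$ is spatially constant. The endpoints are homothetic with the same $v_m$, so they coincide. ∎

We do not address the existence half of the conjecture.

**Method.** An Einstein sine cone carries a one-parameter family of conformal Einstein metrics. We perturb the cone by a transverse traceless (TT) tensor and compute the reduced functional on this family to second order, as in the work of Ambrosetti–Malchiodi [AM] and Brendle [Br] on the Yamabe equation. The main point is that, over a sufficiently unstable link, the derivative of the reduced functional can have any prescribed finite jet. We then smooth the tips with Böhm's Einstein caps. Their curvature blows up, but the $v_m$-equation stays uniformly controlled by Lemma 3.

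## 2. Facts about $v_m$

Let $\tilde g=2\mathsf t\,d\mathsf t\,d\rho+2\rho\,d\mathsf t^2+\mathsf t^2g_\rho$ be the ambient metric of $g$. Then $v_m$ is the coefficient of $\rho^m$ in $(\det g_\rho/\det g)^{1/2}$. With $K=g_\rho^{-1}\partial_\rho g_\rho$, the Fefferman–Graham equations [FG, Chapter 3] include
$$\rho K_\rho+\tfrac\rho2(\operatorname{tr}K)K-(m-1)K-\tfrac12(\operatorname{tr}K)I+g_\rho^{-1}\operatorname{Ric}(g_\rho)=O(\rho^{m-1}),\tag{2.1}$$
$$\operatorname{tr}K_\rho+\tfrac12\operatorname{tr}K^2=O(\rho^{m-1}),\tag{2.2}$$
where $K_\rho=\partial_\rho K$. Equation (2.1) determines $g_\rho$ modulo $\rho^m$ recursively. If $\operatorname{Ric}=(n-1)g$, one may take $g_\rho=(1+\rho/2)^2g$.

We use two results of Graham.

- The quantities $v_m$ and $L$ are universal contraction polynomials in $A$ and the tensors
$$\Omega^{(l)}_{ij}=(\tilde\nabla^{l-1}\tilde R)(\partial_\rho,\partial_i,\partial_j,\partial_\rho;\partial_\rho,\dots,\partial_\rho)\big|_{\mathsf t=1,\rho=0},\qquad 1\le l\le m-2.$$
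See [G, Theorem 1.2, Corollary 1.3, Theorem 1.5].
- One obtains $e^{-2lu}\Omega^{(l)}(g_u)$ from this expression by substituting
$$\partial_i\mapsto\partial_i-u_i\partial_{\mathsf t},\qquad \partial_\rho\mapsto\partial_\rho+\nabla u-\tfrac12|\nabla u|^2\partial_{\mathsf t}.$$
See [G, Proposition 2.1].

In particular, $v_m(g_u)$ and $L(g_u)$ are polynomials in $\nabla u$ and $\nabla^2u$, up to powers of $e^u$.

**Lemma 3.** *Where $\operatorname{Ric}(g)=(n-1)g$, the tensor $e^{-2lu}\Omega^{(l)}(g_u)$ is a universal linear combination of contractions of $g$ and $\nabla^jW\otimes(\nabla u)^{\otimes i}$ with $i\ge j+2$. Here $W$ is the Weyl tensor.*

*Proof.* Put $R_\pm=\mathsf t(1\pm\rho/2)$. Then $\tilde g=-dR_-^2+dR_+^2+R_+^2g$. Its curvature is the purely tangential tensor $R_+^2W$.

Apart from those of $g$, the Christoffel symbols are $-R_+g_{ij}$ and $\delta^i_j/R_+$. They produce no contractions. By induction, a component of $\tilde\nabla^k\tilde R$ with $a$ tangential indices is a combination of uncontracted tensors $\nabla^jW\otimes g\otimes\dots\otimes g$, with powers of $R_+$ as coefficients. Hence $a\ge j+4$.

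In the substitution above, at most two tangential indices come from the free indices. Each of the others carries a factor $\nabla u$. Thus $i\ge a-2\ge j+2$. ∎

## 3. Sine cones and links

On an Einstein manifold, write $\Delta_E=\nabla^*\nabla-2\mathring R$. The linearization of $g^{-1}\operatorname{Ric}$ on TT tensors is $\frac12\Delta_E$. We identify symmetric tensors with endomorphisms.

Let $(N^{n-1},h)$ be closed and connected, with $\operatorname{Ric}=(n-2)h$, and not of constant curvature. Let $\tau$ be a TT tensor with
$$\Delta_E\tau=\lambda\tau,\qquad\int_N|\tau|^2=1.$$
Put $x=-\cos r=\tanh s$, where $0<r<\pi$ and $s\in\mathbb R$. The metrics
$$\gamma_t=\operatorname{sech}^2(s-t)\,(ds^2+h)=e^{-2u_t}\gamma_0,\qquad u_t=\log(\cosh t-x\sinh t),$$
are Einstein with constant $n-1$. The metric $\gamma_0=dr^2+\sin^2r\,h$ is the sine cone. The function $x_t=\tanh(s-t)=-\partial_tu_t$ satisfies $(\Delta_{\gamma_t}+n)x_t=0$.

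The tips have zero capacity. By separation of variables, the eigenvalues of $-\Delta_{\gamma_0}$ are $(l+j)(l+j+n-1)$. Here $j\ge0$ is an integer, $l\ge0$, and $l(l+n-2)$ is an eigenvalue of $N$. The Lichnerowicz–Obata theorem gives $l=0$ or $l>1$. Therefore:

**(S)** *The eigenvalues $0$ and $n$ are simple, with eigenfunctions $1$ and $x$. All other eigenvalues exceed $n$.*

For $f=f(s)\in C_c^\infty(\mathbb R)$, define
$$\gamma_t^\varepsilon=\operatorname{sech}^2(s-t)\big(ds^2+h(e^{\varepsilon f\tau}\cdot,\cdot)\big).$$
Its volume form does not depend on $\varepsilon$, and $f\tau$ is TT for $\gamma_t$.

For $\gamma_0^\varepsilon=dr^2+g_r$, the shape operator of the slices is $\Sigma=\cot r\,I+\frac\varepsilon2f_r\tau$. The tangential Ricci endomorphism is $g_r^{-1}\operatorname{Ric}(g_r)-\partial_r\Sigma-(\operatorname{tr}\Sigma)\Sigma$. The normal component is $-\operatorname{tr}\partial_r\Sigma-\operatorname{tr}\Sigma^2$. These formulas give
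$$\Delta_E(f\tau)=(\mathcal Pf)\tau,\tag{3.1}$$
where
$$\mathcal P=-\partial_r^2-(n-1)\cot r\,\partial_r+\frac{\lambda}{\sin^2r}=\cosh^2\!s\,\big(-\partial_s^2+(n-2)x\partial_s+\lambda\big).$$
Together with the second variation of total scalar curvature on $N$, they also show that $\operatorname{Scal}(\gamma_0^\varepsilon)-n(n-1)=O(\varepsilon^2)$ pointwise, and that
$$\int_N\big(\operatorname{Scal}(\gamma_0^\varepsilon)-n(n-1)\big)dV_h=-\frac{\varepsilon^2}4e(f)+O(\varepsilon^3),\qquad e(f):=f_r^2+\frac{\lambda f^2}{\sin^2r}.\tag{3.2}$$

Our links are products $(N_1^p,h_1)\times(N_2^q,h_2)$ with $p,q\ge2$ and $N_1$ a round sphere. Both $h$ and $\tau$ are invariant under a compact group $G=SO(p+1)\times G_2$.

**Type I.** Here $N_2$ is a round sphere, $G_2=SO(q+1)$, and $\tau$ is a multiple of $qI\oplus(-pI)$. Then $\lambda=-2(n-2)$.

**Type II** ($n\ge8$). Here $N_1=S^{n-6}$. The data $N_2$, $G_2$, $\tau$ come from the next lemma, with $\tau$ extended by zero.

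**Lemma 4.** *For $n\ge8$ there are metrics on $N_2=S^3\times S^2$ with Einstein constant $n-2$, invariant under $G_2=SO(3)\times SO(3)\times\mathbb Z_2$, such that:*

- *there is an invariant TT eigentensor whose eigenvalue $\lambda$ is as negative as we wish;*
- *the first nonzero eigenvalue $\mu$ of $-\Delta$ on invariant functions exceeds $2n$.*

The instability of these metrics is studied in [GHP], [Ve] and [D]. We include the short argument for what we need.

*Proof.* Böhm [B1, §§3–4] constructed Einstein metrics $dr^2+a_i^2g_{S^2}+b_i^2g_{S^2}$, $0\le r\le2T_i$, on $S^3\times S^2$. They have Einstein constant $4$ and are symmetric about $r=T_i$. Moreover $T_i\to\pi/2$, and on compact subsets of $0<r<\pi$ the metrics converge smoothly to the sine cone over $S^2\times S^2$.

On this five-dimensional cone, take $\tau_0=I\oplus(-I)$. Formula (3.1), which holds in any dimension, gives the operator $-\partial_r^2-4\cot r\,\partial_r-6/\sin^2r$. Since $6$ exceeds the Hardy constant $9/4$, this operator is unbounded below on $C_c^\infty(0,1)$.

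Use the tensors $f\tau_0$, extended by reflection, as test tensors on the Böhm metrics. It follows that the lowest eigenvalue of $\Delta_E$ on invariant symmetric tensors tends to $-\infty$. Trace and divergence intertwine the Lichnerowicz Laplacian $\Delta_E+8$ with the nonnegative Hodge Laplacians. So an eigentensor with eigenvalue below $-8$ is TT.

The first nonconstant invariant eigenfunction solves
$$\psi''+H_i\psi'+\mu_i\psi=0,\qquad\psi(0)=1,\quad\psi'(0)=\psi'(T_i)=0.$$
Lichnerowicz's estimate gives $\mu_i\ge5$. The mean curvature $H_i$ decreases to $0$ on $(0,T_i]$, so $\psi'^2+\mu_i\psi^2\le\mu_i$.

If a subsequence of $\mu_i$ converges, the eigenfunctions therefore subconverge uniformly to a bounded solution of $\psi''+4\cot r\,\psi'+\mu_\infty\psi=0$ with $\psi(0)=1$ and $\psi'(\pi/2)=0$. This is a nonconstant even zonal harmonic on $S^5$, so $\mu_\infty\ge12$.

After rescaling to Einstein constant $n-2$, we get $\liminf\mu\ge3(n-2)>2n$. ∎

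## 4. The reduced function

### 4.1. The second variation of $v_m$

**Proposition 5.** *We have $v_m(\gamma_t^\varepsilon)=\nu+\varepsilon^2V_t+O(\varepsilon^3)$, with $V_t$ compactly supported. Moreover $\int_NV_0\,dV_h=-c_m\mathcal E(f)$, where $c_m>0$ and*
$$\mathcal E(f)=\frac1{m-1}\sum_{a=1}^{m-1}\mathcal P^af\,\mathcal P^{m-a}f+\sum_{\substack{a,b\ge1\\a+b<m}}c_{ab}\,\mathcal P^af\,\mathcal P^bf+c_0\,e(f).\tag{4.1}$$
*The constants depend only on $m$. For $m=3$,*
$$\mathcal E(f)=\mathcal Pf\,\mathcal P^2f+10(\mathcal Pf)^2+24e(f).\tag{4.2}$$

*Proof.* By translation we may take $t=0$. Put $z=\rho/(2+\rho)$. Write the ambient family of $\gamma_0^\varepsilon$ as $g_\rho=(1+\rho/2)^2k_z$, and set
$$U=(\det k_z/\det k_0)^{1/2},\qquad B=k_z^{-1}\partial_zk_z.$$
Changing variables in the residue that defines $v_m$ gives
$$v_m=2^{-m}\,[z^m]\big((1-z)^{-m-1}U\big),\tag{4.3}$$
where $[z^m]$ extracts a Taylor coefficient. Equation (2.2) and the identity $v_1=\operatorname{Scal}/(2(n-1))$ become
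$$(\log U)_{zz}=-\tfrac14\operatorname{tr}B^2+O(z^{m-1}),\qquad(\log U)_z(0)=\frac{\operatorname{Scal}-n(n-1)}{n-1}.\tag{4.4}$$

By (3.1), the linearization of (2.1) in $\varepsilon$ is solved by $k_z^{-1}\partial_\varepsilon k_z=\phi(z)\tau$, provided that $\phi(0)=f$ and
$$z(1-z)\phi_{zz}-(m-1)(1-2z)\phi_z+\mathcal P\phi=O(z^{m-1}).$$
The recursion has a unique solution, so this is the first variation modulo $z^m$. Writing $\phi=\sum_{a<m}\phi_az^a$, we get
$$(a+1)(m-1-a)\phi_{a+1}=\big(\mathcal P+a(n-1-a)\big)\phi_a.$$
For $a\ge1$, it follows that $a\phi_a$ is a combination of $\mathcal Pf,\dots,\mathcal P^af$ with leading coefficient $\frac{(m-1-a)!}{(a-1)!\,(m-1)!}$.

Now $B=\varepsilon\phi_z\tau+O(\varepsilon^2)$ modulo $z^{m-1}$. By (4.4) and (3.2), modulo $z^{m+1}$ we have $U=1+O(\varepsilon^2)$ and
$$\int_N(U-1)\,dV_h=-\frac{\varepsilon^2}4\Big(\frac{e(f)}{n-1}z+\sum_{a,b\ge1}\frac{ab\,\phi_a\phi_b}{(a+b)(a+b-1)}z^{a+b}\Big)+O(\varepsilon^3).$$
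Insert this in (4.3). When $a+b=m$, the product of the two leading coefficients is $1/(m-1)!^2$. This gives (4.1) with $c_m^{-1}=2^{m+2}m!\,(m-1)!$.

For $m=3$ we have $\phi_1=\frac12\mathcal Pf$ and $\phi_2=\frac14(\mathcal P+4)\mathcal Pf$, which gives (4.2). ∎

Define
$$\Psi_f(t)=\int_{\mathbb R}x\,\mathcal E\big(f(\cdot+t)\big)\operatorname{sech}^n\!s\,ds=-c_m^{-1}\int x_tV_t\,dV_{\gamma_t}.\tag{4.5}$$
This is quadratic in $f$ and additive for functions with disjoint supports. It satisfies
$$\Psi_{f(\cdot+T)}(t)=\Psi_f(t+T),\qquad\Psi_{f(-\cdot)}(t)=-\Psi_f(-t).\tag{4.6}$$

The expression $\operatorname{sech}^n\!s\;\mathcal E(f)$ is a quadratic form in the $s$-derivatives of $f$, with coefficients polynomial in $x$. For $s<0$ we have $x=-1+2\sum_{k\ge1}(-1)^{k-1}e^{2ks}$. Hence, for large $t$, there is a convergent expansion
$$\Psi_f(t)=\sum_{k\ge0}Q_k(f)e^{-2kt}.\tag{4.7}$$
Here $Q_k(f)$ is the integral of $e^{2ks}$ times a constant-coefficient quadratic form in the derivatives of $f$.

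Extend all quadratic forms to complex $f$ by adding their values on the real and imaginary parts. Define the *symbol* $\hat Q_k(\xi)$ as the value of the integrand of $Q_k$ on $e^{(-k+i\xi)s}$. For real $\chi\in C_c^\infty$,
$$T^{-1}Q_k\big(\chi(s/T)e^{(-k+i\xi)s}\big)\to\hat Q_k(\xi)\int\chi^2\qquad(T\to\infty).$$
So if $\hat Q_k$ changes sign, then $Q_k$ is indefinite on real test functions. Also $Q_0\neq0$, because its symbol has leading term $-\xi^{2m}$.

### 4.2. Indefiniteness

Put $\Lambda=\lambda+(m-1)^2$.

**Lemma 6.** *Let $m\ge3$.*

(a) *If $\Lambda<m(m-2)/3$, then $Q_1$ is indefinite.*

(b) *For each $k\ge2$, $Q_k$ is indefinite once $\lambda$ is sufficiently negative.*

(c) *If $m=3$ and $\lambda=-8$, then $Q_k$ is indefinite for every $k\ge1$.*

*Proof of (a).* By (1.1), the $t$-derivative of $(v_m(\gamma_t^\varepsilon)-v_m(\gamma_t))\,dV_{\gamma_t}$ is the divergence of a compactly supported vector density. Hence $\int V_t\,dV_{\gamma_t}$ is independent of $t$. So replacing $x$ by $1+x$ in (4.5) changes only $Q_0$.

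Make this replacement and let $t\to\infty$. At order $e^{-2t}$ only the first sum in (4.1) contributes, and
$$Q_1(f)=\frac2{m-1}\sum_{a=1}^{m-1}I_a,\qquad I_a=\langle e^{2s}\mathcal P_0^af,\mathcal P_0^{m-a}f\rangle.$$
Here $\mathcal P_0=e^{-2s}\big(\Lambda-(\partial_s+m-1)^2\big)$. The inner product is that of $L^2(e^{ns}ds)$, for which $\mathcal P_0$ is symmetric.

We have $[\mathcal P_0,[\mathcal P_0,e^{2s}]]=-8\mathcal P_0$. Therefore
$$I_{a+1}-2I_a+I_{a-1}=-8\langle f,\mathcal P_0^{m-1}f\rangle.$$
Since $I_0=I_m$, it follows that $I_a=I_0+4a(m-a)\langle f,\mathcal P_0^{m-1}f\rangle$. Thus
$$\tfrac12Q_1(f)=\langle e^{2s}f,\mathcal P_0^mf\rangle+\tfrac23m(m+1)\langle f,\mathcal P_0^{m-1}f\rangle.$$
Evaluating on $e^{(-1+i\xi)s}$ gives
$$\hat Q_1(\xi)=2\Big(\Lambda+\xi^2-\frac{m(m-2)}3\Big)\prod_{c=m-2,\,m-4,\dots,\,2-m}\big(\Lambda-(c+i\xi)^2\big).\tag{4.8}$$
The factors indexed by $c$ and $-c$ are complex conjugates. So the product is positive whenever $\xi\ne0$ and $\Lambda+\xi^2>0$. The first factor changes sign within this range. ∎

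For $m=2$, (4.8) is the square $2(\Lambda+\xi^2)^2$, consistent with convexity in dimension four.

*Proof of (b).* Write $\lambda=-\omega^2$ and $f=e^{i\omega s}\psi$, with $\psi$ fixed. Then $e(f)=O(\omega)$ and
$$e^{-i\omega s}\mathcal Pe^{i\omega s}=2\omega\mathcal T+O(1),\qquad\mathcal T=\cosh^{m-1}\!s\circ(-i\partial_x)\circ\operatorname{sech}^{m-1}\!s.$$
The operator $\mathcal T$ is symmetric in $L^2(\operatorname{sech}^n\!s\,ds)$, and $[\mathcal T,x]=-i$. Hence $\operatorname{Re}\langle x\mathcal T^a\psi,\mathcal T^{m-a}\psi\rangle$ does not depend on $a$. Moreover
$$\mathcal T^m=\cosh^n\!s\;(-i)^m\prod_c(\partial_s+c),\qquad c=m-1,m-3,\dots,1-m,$$
because both sides have the same leading coefficient and the same kernel.

So $\Psi_f(t)$ is a polynomial in $\omega$ of degree at most $m$, and its term of degree $m$ is
$$(2\omega)^m\int\tanh(s-t)\operatorname{Re}\Big(\bar\psi\,(-i)^m\prod_c(\partial_s+c)\psi\Big)ds.$$
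Consequently $(2\omega)^{-m}Q_k(e^{i\omega s}\psi)$ converges to a form in $\psi$ with symbol
$$2(-1)^{k-1}\operatorname{Re}\prod_c\big(\xi+i(k+c)\big).$$

For $\xi>0$, the factors with $|k+c|\le m-1-k$ have positive product. The remaining $j=\min(k,m)\ge2$ factors have $k+c>0$. As $\xi$ decreases from $\infty$ to $0$, their total argument increases from $0$ to $j\pi/2\ge\pi$. Thus the symbol changes sign. Fix two functions $\psi$ on which the limit form has opposite signs, and take $\omega$ large. ∎

*Proof of (c).* Here $\Lambda=-4$, so (a) covers $k=1$. Put $I_{ab}=\langle x\mathcal P^af,\mathcal P^bf\rangle$ in $L^2(\operatorname{sech}^6\!s\,ds)$. Integration by parts gives $\int x\,e(f)\operatorname{sech}^6\!s\,ds=I_{01}-3I_{00}$. The identity $[\mathcal P,[\mathcal P,x]]=2(\mathcal Px+x\mathcal P)+24x$ gives
$$I_{11}=I_{02}-2I_{01}-12I_{00},\qquad I_{12}=I_{03}-2I_{11}-2I_{02}-24I_{01}.$$
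By (4.2),
$$\Psi_f(0)=I_{03}+6I_{02}-16I_{01}-168I_{00}=\langle xf,(\mathcal P\mathcal D-4\mathcal D-72)f\rangle,$$
where $\mathcal D=(\mathcal P+4)(\mathcal P+6)$.

Put $S=\operatorname{sech}s$ and $C_j(\zeta)=\prod_{c=j-1,j-3,\dots,1-j}(\Lambda-(\zeta+c)^2)$. Then
$$\mathcal P\mathcal D=S^{-6}C_3(\partial_s),\qquad\mathcal D=S^{-5}C_2(\partial_s)\,S.$$
For $\lambda=l(l+4)$ with $l\in\mathbb N$, these identities express the conformal covariance of $\Delta^3$ and $\Delta^2$ between $\mathbb R^6$ and $S^6$. They are polynomial in $\lambda$, so they hold for every $\lambda$. In our case
$$C_3=-(\zeta^2+4)(\zeta^4+64),\qquad C_2=\zeta^4+6\zeta^2+25,$$
and
$$\Psi_f(0)=\int\Big(xf\,C_3(\partial_s)f-4xSf\,C_2(\partial_s)(Sf)-72xS^6f^2\Big)ds.$$

Now expand, using $S=2\sum_{a\ge0}(-1)^ae^{(2a+1)s}$, $xS=-S'$ and $xS^6=-\frac16(S^6)'$. This gives $\hat Q_k=2(-1)^{k-1}D_k$, where
$$D_k(\xi)=\operatorname{Re}C_3(k+i\xi)+8k\sum_{d=k-1,\,k-3,\dots,\,1-k}\operatorname{Re}C_2(d+i\xi)+768k\binom{k+2}5.$$
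For large $\xi$, $D_k(\xi)\sim\xi^6>0$.

We have $\sum d^2=k(k^2-1)/3$ and $\sum d^4=k(k^2-1)(3k^2-7)/15$. So at $\xi=2k$ the three terms of $D_k$ are
$$-117k^6+28k^4+192k^2-256,\qquad 8k^2\big(\tfrac{41}5k^4-\tfrac{44}3k^2+\tfrac{352}{15}\big),\qquad\tfrac{32}5k^2(k^2-1)(k^2-4).$$
Their sum is
$$D_k(2k)=-45k^6-\tfrac{364}3k^4+\tfrac{1216}3k^2-256,$$
which is negative for $k\ge2$. ∎

### 4.3. Prescribing jets

**Lemma 7.** *Suppose $Q_1,\dots,Q_J$ are indefinite, and let $\mathsf p$ be a real polynomial of degree at most $2J$. Then there are real $f_\sigma\in C_c^\infty(\mathbb R)$ such that*
$$\sigma^{-2J}\Psi_{f_\sigma}(\sigma t)\to\mathsf p(t)\quad\text{in }C^1[-1,1]\text{ as }\sigma\downarrow0.$$

*Proof.* Choose one test function with $Q_0\ne0$. For each $1\le k\le J$, choose two on which $Q_k$ has opposite signs. For each of these functions $f$, take a sequence of translates $f(\cdot+T)$ with $T\to\infty$. Arrange that all the supports are disjoint and lie in $s<0$. Let $\mathcal S$ consist of these translates and their reflections.

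We claim that the $2J$-jets at $0$ of the functions $\Psi_f$, $f\in\mathcal S$, lie in no closed half-space through the origin. A nonzero linear functional on $2J$-jets has the form $\Psi\mapsto(\mathsf q(\partial_t)\Psi)(0)$, with $\mathsf q\neq0$ of degree at most $2J$. By (4.6) and (4.7), its values for $f(\cdot+T)$ and for the reflection of this function are
$$\sum_k\mathsf q(-2k)Q_k(f)e^{-2kT}\qquad\text{and}\qquad-\sum_k\mathsf q(2k)Q_k(f)e^{-2kT}.$$
There is a least $k\in\{0,\dots,J\}$ for which $\mathsf q(2k)$ or $\mathsf q(-2k)$ is nonzero. The corresponding term dominates for large $T$. It takes both signs: by reflection if $k=0$, and by indefiniteness if $k\ge1$. This proves the claim.

Hence the convex cone generated by these jets is all of $\mathbb R^{2J+1}$, and finitely many $f_i\in\mathcal S$ already generate it. Since $\Psi_{\sum c_if_i}=\sum c_i^2\Psi_{f_i}$, we can choose $f_\sigma=\sum c_i(\sigma)f_i$, with bounded coefficients, so that
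$$\Psi_{f_\sigma}(t)=\sigma^{2J}\mathsf p(t/\sigma)+O(t^{2J+1}).$$
The remainder is uniform in $\sigma\le1$ and may be differentiated. ∎

## 5. Smoothing the tips

Fix a link of Type I or II. Constants in this section may depend on the link, but not on $\delta$.

### 5.1. Einstein caps

Put $d=n-1$. Consider metrics $dr^2+a^2h_1+b^2h_2$ on $D^{p+1}\times N_2$ with Einstein constant $d\chi$ and initial data
$$a(0)=0,\quad a'(0)^2=\tfrac{n-2}{p-1},\quad b(0)=\delta,\quad b'(0)=0.$$
This singular initial value problem has a unique smooth local solution, which depends continuously on $\chi$; see [B1, Theorem 2.3] and [EW]. The equations involve only the dimension and the Einstein constant of $N_2$.

We call the solution with $\chi=1$ the *$\delta$-cap*. Put
$$R=(a^pb^q)^{1/d},\qquad y=\log(a/b),\qquad w=Ry'.$$
The next lemma is a form of Böhm's convergence theorem [B1], [B2]. The proof uses his Lyapunov function.

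**Lemma 8.** *As $\delta\to0$, the $\delta$-caps rescaled by $\delta^{-2}$ converge locally smoothly to a complete Ricci-flat metric. For small $\delta$, the cap exists on $r\le1$ and satisfies $0<R'/R\le1/r$ there. For each $\theta>0$ there is $r_0$ such that, for small $\delta$,*
$$\Big|\frac a{\sin r}-1\Big|+\Big|\frac b{\sin r}-1\Big|+|a'-\cos r|+|b'-\cos r|<\theta\qquad\text{on }[r_0\delta,1].$$

*Proof.* The Einstein equations give
$$RR''=-\chi R^2-\frac{pq}{d^2}w^2,\qquad Rw'=-(d-1)\big(R'w+e^{2py/d}-e^{-2qy/d}\big),$$
$$E:=R'^2+\chi R^2=\frac{pq\,w^2}{d^2(d-1)}+\frac{pe^{-2qy/d}+qe^{2py/d}}d.$$
So $E$ is a proper function of $(y,w)$. Its minimum is $1$, attained only at the origin. Also $RE'=-2pq\,d^{-2}R'w^2$, and $R'>0$ initially.

First take $\chi=0$ and $b(0)=1$. Then $R'=\sqrt E\ge1$ and $E$ is nonincreasing, so the solution exists for all $r$. In the time variable $\int dr/R$, which tends to infinity, $(y,w)$ solves an autonomous planar system. The function $E$ strictly decreases along every orbit other than the origin. Hence $(y,w)\to0$, $E\to1$ and $R/r\to1$.

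The rescaled $\delta$-cap has $b(0)=1$ and $\chi=\delta^2$, so it converges to this solution. Given a small $\theta$, we can therefore choose $r_0$ so that, for small $\delta$, the $\delta$-cap has $E<1+\theta$ and $|R/r-1|<\theta$ at $r=r_0\delta$.

The bound $1\le E<1+\theta$ persists while $R'>0$. It gives $y,w=O(\sqrt\theta)$. While $R\le0.9$, it also gives $(\arcsin R)'=1+O(\theta)$. Since $\sin1<0.9$, these estimates continue to $r=1$. This proves the last assertion, after renaming $\theta$. Finally, $R$ is concave with $R(0)=0$, so $R'/R\le1/r$. ∎

Replace the end $r\le1$ of the sine cone by the $\delta$-cap, interpolating $a$ and $b$ to $\sin r$ on $[\frac12,1]$ with a fixed cutoff. Do the same at $r=\pi$. At that end, collapse $N_2$ for Type I and collapse $N_1$ again for Type II. We obtain smooth $G$-invariant metrics $g_\delta$ on
$$M=S^n\ \ \text{(Type I)},\qquad M=S^{n-5}\times S^3\times S^2\ \ \text{(Type II)}.$$
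They are Einstein outside the two gluing regions. They converge to $g_0:=\gamma_0$ smoothly on compact subsets of $0<r<\pi$. The function $x$ is smooth on $M$.

### 5.2. Uniform estimates

Put $\ell=(\sin^2r+\delta^2)^{1/2}$. By Lemma 8 and the differentiated Einstein equations, the metrics $g_\delta$ have uniformly bounded geometry at scale $\ell$. In particular,
$$|\nabla^jW|\le C_j\ell^{-j-2}.\tag{5.1}$$

Let $\|\cdot\|_Y$ be the supremum of the scale-invariant $C^{0,1/2}$ norms on balls of radius $c\ell$, for a fixed small $c$. Put
$$\|u\|_X=\|u\|_Y+\|\ell^{-1}\nabla u\|_Y+\|\nabla^2u\|_Y.$$
Let $X_\delta$ and $Y_\delta$ be the corresponding Banach spaces of $G$-invariant functions. We allow $\delta=0$, in which case the functions are defined on the open sine cone.

**Lemma 9.** *For small $\delta\ge0$, the operator $\mathcal L_\delta:X_\delta\times\mathbb R\to Y_\delta\times\mathbb R$ given by*
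$$\mathcal L_\delta(u,\kappa)=\Big(\nu(\Delta+n)u-\kappa x,\ \int xu\,dV_{g_\delta}\Big)$$
*satisfies $\|(u,\kappa)\|\le C_*\|\mathcal L_\delta(u,\kappa)\|$. It is invertible when $\delta>0$.*

*Proof.* We first show that
$$\|u\|_X\le C\big(\|\Delta u\|_Y+\sup|u|\big).\tag{5.2}$$
Normalize the quantity in parentheses to be $1$. Away from the caps, (5.2) is the usual Schauder estimate. The two caps are treated alike, so consider $r\le\frac12$.

Write $u=u^0(r)+u^\perp$, where $u^0$ is the average over $N$. We have $|(R^d(u^0)')'|\le R^d$, and $R$ is increasing. Hence $|u^0(r)-u^0(0)|\le r^2/2$.

For Type I, $u^\perp=0$. For Type II, let $\zeta(r)=\|u^\perp(r,\cdot)\|_{L^2(N_2)}$. Wherever $\zeta>0$,
$$\Delta\zeta\ge\mu b^{-2}\zeta-C.$$
By Lemma 4 we can choose $\theta>0$ with $\mu>2n(1+\theta)$. By Lemma 8, $b^2\le(1+\theta)\psi$, where $\psi=r^2+C_1\delta^2$ for a suitable $C_1$. Also $\Delta\psi=2+2d\,rR'/R\le2n$. Thus
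$$\Delta\psi-\mu b^{-2}\psi\le2n-\frac\mu{1+\theta}<0.$$
The maximum principle gives $\zeta\le C\psi$. When $\delta=0$, we use here that $\zeta\to0$ at the tip, which holds because $u\in X_0$.

So the root mean square of $u-u^0(0)$ on each ball of radius $c\ell$ in the cap is at most $C\ell^2$. Rescaled interior Schauder estimates now give (5.2).

Suppose the estimate of the lemma fails. Then there are $\delta_i\to0$ and unit vectors $(u_i,\kappa_i)$ with $\mathcal L_{\delta_i}(u_i,\kappa_i)\to0$. A subsequence converges locally to some $(u,\kappa)\in X_0\times\mathbb R$ with $\mathcal L_0(u,\kappa)=0$. Integrating against $x$ gives $\kappa=0$. Then (S) and $\int xu=0$ give $u=0$. The $u_i$ are uniformly Lipschitz, so $\sup|u_i|\to0$. This contradicts (5.2).

For $\delta>0$ the operator is Fredholm of index zero, and hence invertible. ∎

The next lemma concerns all functions, not only invariant ones.

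**Lemma 10.** *There is $\theta_0>0$ with the following property. Let $0<\delta<\theta_0$. Let a metric $\hat g$ and a symmetric tensor $L$ be $\theta_0$-close in $C^0$ to $g_\delta$ and $\nu g_\delta^{-1}$, respectively. Then*
$$\mathcal H(\phi)=\int\big(L(d\phi,d\phi)-n\nu\phi^2\big)dV_{\hat g}$$
*is positive definite on $Z=\{\phi\in H^1(M):\int\phi\,dV_{\hat g}=\int x\phi\,dV_{\hat g}=0\}$.*

*Proof.* Otherwise, letting $\theta_0\to0$, we find $\phi_i\in Z$ with unit $L^2$ norm and $\int|\nabla\phi_i|^2\le n+o(1)$. The metrics $g_\delta$ have uniformly positive Ricci curvature and volume bounded below. They therefore satisfy a uniform Sobolev inequality, and no $L^2$ mass is lost at the tips. A weak limit on the sine cone has unit norm, is orthogonal to $1$ and $x$, and has energy at most $n$. This contradicts (S). ∎

## 6. Proof of Theorem 1

The parameters are chosen in this order: the link, a radius $\varrho$, a number $t_0$, the profile $f$, then $\varepsilon$, and finally $\delta$. We may assume that $\eta$ is small.

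**Step 1: the link.** Use Lemma 6 to choose a link for which $Q_1,\dots,Q_J$ are indefinite.

- For $n=6$, take the Type I link $S^2\times S^3$. It has $\lambda=-8$, so (c) applies.
- For $n\ge8$, take a Type II link with $\lambda$ sufficiently negative. Then (a) and (b) apply.
- For $J=1$ and $n=8,10,12$, any Type I link also works by (a), since $\Lambda=(m-1)(m-5)<m(m-2)/3$.

**Step 2: reduction to one parameter.** For any profile $f$, put $g_{\delta,\varepsilon}=g_\delta+(\gamma_0^\varepsilon-\gamma_0)$ and
$$\mathcal G_{\delta,\varepsilon}(u,\kappa)=\Big(v_m(e^{-2u}g_{\delta,\varepsilon})-\nu-\kappa x,\ \int xu\,dV_{g_\delta}\Big).$$

Outside the gluing regions and the support of $f$, the metric $g_{\delta,\varepsilon}$ is Einstein. There, by Lemma 3 and (5.1), the quantities $v_m$ and $L$ of $e^{-2u}g_{\delta,\varepsilon}$ are, up to powers of $e^u$, polynomials in $\nabla^2u$ and $\ell^{-1}\nabla u$. Their coefficients are uniformly bounded in the $Y$-norm. On the remaining compact set the metrics are uniformly smooth.

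Hence $\mathcal G_{\delta,\varepsilon}:X_\delta\times\mathbb R\to Y_\delta\times\mathbb R$ is smooth in $(u,\kappa,\varepsilon)$. Its derivatives of each order are bounded on the unit ball, uniformly in small $\delta\ge0$. The map $\mathcal G_{\delta,0}$ does not involve $f$. As $\delta\to0$,
$$\mathcal G_{\delta,0}(0)\to0,\qquad D\mathcal G_{\delta,0}(0)-\mathcal L_\delta\to0,$$
because both errors are supported in the gluing regions.

We can therefore fix a small $\varrho>0$, independent of $f$, such that the following hold on the closed ball of radius $\varrho$ whenever $\varepsilon$ and $\delta$ are small (depending on $f$):

- $\|D\mathcal G_{\delta,\varepsilon}-\mathcal L_\delta\|\le1/(2C_*)$;
- the metric $e^{-2u}g_{\delta,\varepsilon}$ satisfies conclusion 2 of the theorem and the closeness hypotheses of Lemma 10.

In particular, on this ball, including when $\delta=0$,
$$\|(u,\kappa)-(\tilde u,\tilde\kappa)\|\le2C_*\|\mathcal G_{\delta,\varepsilon}(u,\kappa)-\mathcal G_{\delta,\varepsilon}(\tilde u,\tilde\kappa)\|.\tag{6.1}$$

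Choose $t_0>0$, also independent of $f$, so that for $|t|\le t_0$
$$\|u_t\|_{X_0}<\varrho,\qquad C_*\Big|\int xu_t\,dV_{\gamma_0}\Big|<\frac\varrho4,\qquad\int xx_t\,dV_{\gamma_t}>0.$$
For small $\varepsilon$ and small $\delta>0$, the contraction principle gives a unique solution $(u,\kappa_\delta)$ in the ball of
$$\mathcal G_{\delta,\varepsilon}(u,\kappa_\delta)=\Big(0,\int xu_t\,dV_{\gamma_0}\Big).\tag{6.2}$$
It depends smoothly on $(t,\varepsilon)$, with all derivatives bounded uniformly in $\delta$.

Put $\hat g_t=e^{-2u}g_{\delta,\varepsilon}$. Then
$$v_m(\hat g_t)=\nu+\kappa_\delta x.\tag{6.3}$$
This equation is elliptic because $L>0$, so $\hat g_t$ is smooth.

By (1.1), the one-form $\phi\mapsto\int\phi(\nu-v_m)\,dV$ on the conformal class is closed. Let $\mathcal F$ be a primitive, and put $\Phi(t)=\mathcal F(\hat g_t)$. Then
$$\Phi'=\kappa_\delta\beta_\delta,\qquad\beta_\delta:=-\int x\,\partial_tu\,dV_{\hat g_t}=\frac1n\,\partial_t\int x\,dV_{\hat g_t}.$$

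**Step 3: expansion of $\Phi'$.** As $\delta\to0$, the solutions of (6.2) subconverge locally to solutions of (6.2) with $\delta=0$, lying in the same ball. By (6.1) the limit is unique. Thus $\kappa_\delta$ and $\int x\,dV_{\hat g_t}$ converge pointwise in $(t,\varepsilon)$. By the derivative bounds, they converge smoothly. Write $\kappa_0$ and $\beta_0$ for the limits of $\kappa_\delta$ and $\beta_\delta$.

Now take $\delta=0$. At $\varepsilon=0$ the solution is $(u_t,0)$, so
$$\beta_0(t,0)=\int xx_t\,dV_{\gamma_t}>0.$$
Proposition 5 and (6.1) give $\|u-u_t\|_X+|\kappa_0|=O(\varepsilon^2)$. Taylor expansion then gives, in $Y_0$,
$$\kappa_0x=\varepsilon^2V_t+\nu(\Delta_{\gamma_t}+n)(u-u_t)+O(\varepsilon^3).$$
Integrate against $x_t\,dV_{\gamma_t}$. There are no boundary terms at the tips, since $u-u_t\in X_0$. By (4.5),
$$\kappa_0\beta_0=-c_m\varepsilon^2\Psi_f(t)+O(\varepsilon^3).$$
The left side is smooth in $(t,\varepsilon)$, so this expansion holds in $C^1$ with respect to $t$. Letting first $\delta\to0$ and then $\varepsilon\to0$, we conclude that
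$$\varepsilon^{-2}\Phi'\to-c_m\Psi_f\quad\text{in }C^1[-t_0,t_0].\tag{6.4}$$
Also $\beta_\delta>0$ for small $\varepsilon$ and $\delta$.

**Step 4: the solutions.** Choose a polynomial $\mathsf p$ of degree $2J$ with $2J$ simple zeros in $(-1,1)$, at which a primitive of $\mathsf p$ takes distinct values. The last condition can be arranged by adding a small constant to $\mathsf p$.

Take $f=f_\sigma$ from Lemma 7, with $\sigma<t_0$ small. Then take $\varepsilon>0$ small, and then $\delta>0$ small. By (6.4), $\Phi$ has $2J$ nondegenerate critical points with distinct critical values. At $J$ of them $\Phi''>0$, and at the other $J$ we have $\Phi''<0$.

At each critical point $\kappa_\delta=0$, so $v_m(\hat g_t)=\nu$ by (6.3). This proves conclusions 1 and 2. The class is not locally conformally flat, because near $r=\pi/2$ the metric $g_{\delta,\varepsilon}$ is $C^2$-close to $\gamma_0$, whose Weyl tensor is nonzero.

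**Step 5: the inequality (A).** At each solution, (1.2) equals $\mathcal H(\phi-\bar\phi)$. The lowest eigenspace of $\mathcal H$ consists of the constants. So (A) holds if the second eigenvalue of $\mathcal H$ is positive, and (1.2) takes a negative value if that eigenvalue is negative.

Put $\dot u=\partial_tu$ and differentiate (6.3) at a zero of $\kappa_\delta$. By (1.1),
$$\nabla_i(L^{ij}\nabla_j\dot u)+n\nu\dot u=(\partial_t\kappa_\delta)\,x.$$
Hence $\dot u$ is $\mathcal H$-orthogonal to the hyperplane $\{\int x\phi\,dV_{\hat g_t}=0\}$. It does not lie in this hyperplane, because $\beta_\delta>0$. Moreover
$$\mathcal H(\dot u)=(\partial_t\kappa_\delta)\beta_\delta=\Phi''.$$

If $\Phi''>0$, Lemma 10 shows that $\mathcal H$ is positive definite on $Z\oplus\mathbb R\dot u$, which has codimension one. By the min–max principle the second eigenvalue is positive. Thus $\hat g_t\in\mathcal C^+_{(A)}$.

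If $\Phi''<0$, choose $c$ so that $\phi_0=1-cx$ lies in the hyperplane. Since $\int x\,dV_{\gamma_0}=0$, we have $c=O(\varrho)+o(1)$. So $\mathcal H(\phi_0)<0$, provided $\varrho$ was fixed small enough. Then $\mathcal H$ is negative definite on the span of $\phi_0$ and $\dot u$, and its second eigenvalue is negative. This proves conclusion 3.

**Step 6: the solutions are not isometric.** An isometry $\varphi$ between two of the solutions is a conformal diffeomorphism of the class. Such a map preserves $d\mathcal F$, so $\mathcal F(\varphi^*g)-\mathcal F(g)$ does not depend on the metric $g$ in the class.

The class is not that of the round sphere. By the Ferrand–Obata theorem [Fe], its conformal group preserves some metric in the class. So the difference is zero, and isometric solutions have the same value of $\mathcal F$. Our $2J$ critical values are distinct, which completes the proof. ∎
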